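\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\dbs}{d_{\mathrm{BS}}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\scal}{scal}

\title[Hidden symmetries and local geometry]{Hidden symmetries and the local geometry\\ of hyperbolic knot complements}
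\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{hyperbolic knot complement, hidden symmetry, geometric limit, Benjamini--Schramm convergence.}
\subjclass[2020]{Primary: 57K32; Secondary: 57K10, 57M10.}

\begin{document}

\begin{abstract}
We show that hidden symmetries place no restriction on the local geometry of large knot complements. To every hyperbolic knot $J\subset\Sp^3$ we associate hyperbolic knots with hidden symmetries whose complements look like twelve copies of the complement of $J$: the volume is $12\vol(\Sp^3\setminus J)$ up to a universal additive constant, and the local statistics agree asymptotically. Hence, as volume tends to infinity, knots with hidden symmetries have exactly the same Benjamini--Schramm limits as arbitrary knots. We also prove that a tame, one-ended hyperbolic $3$-manifold of infinite volume is a geometric limit of knot complements with hidden symmetries if and only if it embeds in $\Sp^3$. The proofs combine a Brunnian construction in a Bianchi orbifold with an additive volume bound for drilling and a stability property of degree one maps.
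\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K\subset\Sp^3$ be a hyperbolic knot, with complement $M_K=\Hy^3/\Gamma_K$. We say that $K$ has \textit{hidden symmetries} if the commensurator of $\Gamma_K$ in $\mathrm{Isom}(\Hy^3)$ is larger than its normalizer. Neumann and Reid \cite[Proposition 9.1]{NR} showed that this happens exactly when $M_K$ covers an orbifold with a rigid cusp, and they asked which knots have this property. The question is central to the commensurability problem for knots, since a knot complement without hidden symmetries is commensurable with at most two others \cite{BBCW}. For three decades the only examples were the figure-eight knot and the two dodecahedral knots. DeBlois--Gharagozlou--Hoffman \cite{DGH} recently found four more by a computer search.

Most work on the question has used hyperbolic geometry to rule hidden symmetries out. Reid--Walsh \cite{RW} did so for the non-arithmetic two-bridge knots. Meyer--Millichap--Trapp \cite{MMT} constructed fully augmented links (FALs) with many hidden symmetries, and suggested at the end of their paper that the highly twisted knots obtained by filling FALs have none. Hoffman--Millichap--Worden \cite{HMW} confirmed this for sufficiently long fillings. Further families are treated in \cite{CDM}, \cite{CDHMMW} and \cite{Mondal}. The common strategy in these last four papers is to pass to a geometric limit of the knots and to find something in the limit that is incompatible with a rigid cusp. Its success led Chesebro--DeBlois--Mondal to conjecture that only finitely many knots of bounded volume have hidden symmetries \cite[Conjecture 0.1]{CDM}.

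Here, we ask how much of the geometry of a knot complement is actually constrained by hidden symmetries. Our main theorem says that the bulk of it is not constrained at all. To state it, recall that a finite-volume orbifold $\Hy^3/\Lambda$ determines a probability measure on the compact space of closed subgroups of $\PSL_2(\C)$, namely the distribution of $g^{-1}\Lambda g$ for a random $g\in\Lambda\backslash\PSL_2(\C)$. This measure records the geometry seen from a random point. Weak convergence of these measures is called \textit{Benjamini--Schramm convergence} \cite{ABB}, and we fix a metric $\dbs$ inducing it.

\begin{thm}\label{thm:BS}
There is a constant $C$, and for each hyperbolic knot $J\subset\Sp^3$ there is an infinite set $\mathcal K(J)$ of hyperbolic knots with hidden symmetries, such that:
\begin{enumerate}
\item $|\vol(M_K)-12\vol(M_J)|\le C$ for all $K\in\mathcal K(J)$;
\item if $\vol(M_{J_n})\to\infty$ and $K_n\in\mathcal K(J_n)$, then $\dbs(M_{J_n},M_{K_n})\to0$.
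\end{enumerate}
In particular, every Benjamini--Schramm limit of knot complements with volumes tending to infinity is a Benjamini--Schramm limit of knot complements with hidden symmetries.
\end{thm}

Our second result concerns pointed limits. Purcell--Souto \cite{PS} proved that every tame, one-ended hyperbolic $3$-manifold that embeds in $\Sp^3$ is a geometric limit of knot complements. In infinite volume, all of these limits can be reached through knots with hidden symmetries.

\begin{thm}\label{thm:pointed}
Let $N$ be a complete, orientable hyperbolic $3$-manifold of infinite volume, with finitely generated fundamental group and one topological end. Then $N$ is a geometric limit of knot complements with hidden symmetries if and only if $N$ embeds in $\Sp^3$.
\end{thm}

For example, such knot complements contain embedded balls of arbitrarily large radius. Part (i) of Theorem \ref{thm:BS}, for a single $J$, already shows that the conjecture of \cite{CDM} fails and answers \cite[Question 8.1]{DGH}. In fact the volumes of knots with hidden symmetries have order type $\omega^\omega$; see Corollary \ref{cor:volumes}.

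Both theorems rest on the following topological statement. We call a compact $3$-manifold with non-empty boundary \textit{excellent} if, after its boundary tori are removed, it has a complete finite-volume hyperbolic metric with totally geodesic boundary.

\begin{thm}\label{thm:template}
Let $B$ be a compact, connected, oriented $3$-manifold with no spheres in its boundary. The connected sum of twelve copies of $B$ contains a knot whose exterior is excellent and is a twelvefold cover of an orbifold with boundary $\Sp^2(3,3,3)\sqcup\partial B$. The covering restricts to the identity on each copy of $\partial B$.
\end{thm}

To prove Theorem \ref{thm:template}, we start from the cover of a Bianchi orbifold by the figure-eight knot complement. We find a curve in the orbifold with one lift that bounds a disk in $\Sp^3$ missing all of the other lifts. Iterated commutators, used as in the classical construction of Brunnian links, spread this property to all twelve sheets. The result is a handlebody in the orbifold whose lifts are unknotted and unlinked, and which can therefore be replaced by any handlebody exterior of the same genus. Hyperbolicity comes from a theorem of Myers \cite{Myers}. In spirit this step is close to the imitation theory of Kawauchi \cite{Kawauchi}.

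To apply Theorem \ref{thm:template} to an arbitrary knot $J$, we need a thrice-punctured sphere along which to cut. We create one by drilling a crossing circle, and we must then show that this changes little, although the circle need not be short. Perelman's volume inequality, which was applied to drilling by Agol and Dunfield \cite{AST}, bounds the change in volume by a universal constant. The natural map of Besson--Courtois--Gallot \cite{BCG} converts this bound into control of the local geometry.

The paper has five further sections. Section \ref{sec:curve} constructs the curve, and Section \ref{sec:handlebody} constructs the handlebody. Theorem \ref{thm:template} is proved in Section \ref{sec:template}, Theorem \ref{thm:pointed} in Section \ref{sec:limits}, and Theorem \ref{thm:BS} in Section \ref{sec:BS}. Throughout, we use Thurston's hyperbolization theorem for pared manifolds \cite{Morgan} and his hyperbolic Dehn filling theorem \cite{Thurston}. The latter says that long fillings are hyperbolic and converge geometrically to the unfilled manifold, with volumes converging strictly from below.

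\section{A curve in the Bianchi orbifold}\label{sec:curve}

In this section we fix notation for the figure-eight knot and find the curve from which everything else is built.

\subsection{The figure-eight cover}
Let $\zeta=e^{2\pi i/3}$ and $G=\PSL_2(\Z[\zeta])$. This group contains the rotation $r(z)=\zeta z$ and the elements
\[
a=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
b=\begin{pmatrix}1&0\\-\zeta&1\end{pmatrix},\qquad
w=\begin{pmatrix}0&-\zeta\\ \zeta^2&0\end{pmatrix}.
\]
Here $w(z)=e^{i\pi/3}/z$ is an involution, and multiplication gives $waw^{-1}=b$. The subgroup $\Gamma=\langle a,b\rangle$ has index $12$ in $G$. It is the group of the figure-eight knot, and $a$ and $b$ are meridians \cite{Riley}, \cite[Section 1.4.3]{MR}.

The stabilizer of $\infty$ in $G$ is $G_\infty=\{z\mapsto\zeta^jz+\lambda:\lambda\in\Z[\zeta]\}$. Let $e$ be the geodesic from $0$ to $\infty$. Its stabilizer is the group $\langle r,w\rangle$ of order six. Its translates are the edges of the tessellation of $\Hy^3$ by regular ideal tetrahedra, so distinct translates are disjoint.

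Use coordinates $(z,t)$ on the upper half-space, and let $\Omega$ be the complement of the $G$-translates of $\{t>2\}$. Put
\[
M=\Omega/\Gamma,\qquad \cO=\Omega/G,\qquad p\colon M\to\cO .
\]
Then $p$ has degree $12$ and $\partial\cO=\Sp^2(3,3,3)$. We write $\Sp^3=M\cup V$, where $V$ is a solid torus.

Fix a small $\epsilon>0$. Let $\cN_0\subset\cO$ be the union of the images of the slab $\{3/2\le t\le2\}$ and of the tube $\Omega\cap\{|z|\le\epsilon t\}$ around $e$.

\begin{defn}
A \textit{tubed collar} is a suborbifold $\cN\subset\cO$ obtained from $\cN_0$ by successively attaching finitely many $1$-handles that miss the singular set. Its frontier is denoted $F(\cN)$, and we set $H(\cN)=V\cup p^{-1}(\cN)\subset\Sp^3$. A \textit{curve on} $F(\cN)$ is a simple closed curve missing the cone points, and its \textit{lifts} are the components of its preimage in $\partial H(\cN)$. A lift is \textit{capped} if it is null-homotopic in $H(\cN)$.
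\end{defn}

Note that $p^{-1}(\cN)$ is a collar of $\partial M$ with $1$-handles attached. By general position, its complement in $M$ is connected and carries all of $\pi_1(M)$.

\subsection{A capped lift}

\begin{lem}\label{lem:curve}
There is a curve $\gamma$ on $F(\cN_0)$ with a lift $\gamma_0$ that maps homeomorphically to $\gamma$, is capped, and is non-trivial in $\pi_1(M)$.
\end{lem}

\begin{proof}
The preimage of $F(\cN_0)$ in $\Hy^3$ consists of horospheres with disks removed, joined by cylinders. On the cylinder around $e$ use coordinates $\theta=\arg z$ and $s\in[-1,1]$, where $s$ is proportional to $\log(|z|^2+t^2)$ and equals $1$ on the horosphere $t=3/2$. Then
\[
r(\theta,s)=(\theta+2\pi/3,\,s),\qquad w(\theta,s)=(\pi/3-\theta,\,-s).
\]
Consider the two arcs
\[
h=\{\theta=\tfrac{\pi}{6}(1-s),\ 0\le s\le1\},\qquad
h'=\{\theta=\pi+\tfrac{\pi}{6}(1-s),\ 0\le s\le1\}.
\]
Their lower endpoints $q=(\pi/6,0)$ and $q'=(7\pi/6,0)$ are fixed by $w$. The upper endpoints of $h$ and of $a(h')$ are joined by a segment $\sigma$ of the horosphere $t=3/2$ lying over the real interval $(0,1)$. Let $\alpha=h\cup\sigma\cup a(h')$.

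We claim that $\alpha$ embeds in $\cO$. Since $\pi$ is not a multiple of $2\pi/3$, no two points of $h\cup h'$ are equivalent under $\langle r,w\rangle$, and only $q$ and $q'$ have non-trivial stabilizers. The group $G_\infty$ preserves the tiling of $\C$ by equilateral triangles with vertices $\Z[\zeta]$ and contains no half-turn, so it acts freely on the edges of this tiling. Hence no two points of $\sigma$ are equivalent, and none is singular. The image $\bar\alpha$ of $\alpha$ is therefore an embedded arc in $F(\cN_0)$ that joins two cone points of order two and meets no others. Let $\gamma$ be the boundary of a regular neighborhood $\mathcal D$ of $\bar\alpha$ in $F(\cN_0)$.

The path $w(\alpha)\cup\alpha$ runs from $wa(q')=bw(q')=b(q')$, through $q$, to $a(q')$. Its endpoints differ by $ab^{-1}\in\Gamma$, so it projects to a closed curve $\gamma_*$ that is non-trivial in $\pi_1(M)$. As $w\notin\Gamma$, the curve $\gamma_*$ is a component of $p^{-1}(\bar\alpha)$ of degree two over $\bar\alpha$. The component of $p^{-1}(\mathcal D)$ containing it is the annulus that double covers a disk with two cone points. Each boundary curve of this annulus maps homeomorphically to $\gamma$. Let $\gamma_0$ be one of them; it is parallel to $\gamma_*$.

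It remains to see that $\gamma_*$ is null-homotopic in $H(\cN_0)$. Let $o=(0,1)$, and let $\lambda$ be the path that rises from $o$ to height $3/2$, follows the horosphere to the point over $1$, and descends to $a(o)$. Pushing the cylinders to their axes shows that $\gamma_*$ is freely homotopic in $p^{-1}(\cN_0)$ to the projection of $w(\lambda)^{-1}\lambda$. Now $\lambda$ projects to a loop that runs out to the collar of $\partial M$, goes around the meridian $a$, and returns the way it came. Likewise $w(\lambda)$ projects to such a loop for the meridian $b$. Both loops are null-homotopic in $H(\cN_0)$, which contains $V$.
\end{proof}

\section{Handlebodies with unknotted lifts}\label{sec:handlebody}

The goal of this section is to pass from one capped lift to twelve. Call a curve on $F(\cN)$ \textit{split} if it has twelve lifts and these are non-trivial in $\pi_1(M)$. The twelve lifts represent conjugate elements of $G$, so it is enough that one of them be non-trivial. We begin with a way of choosing arcs.

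\begin{lem}\label{lem:arc}
Let $x$ and $y$ be disjoint curves on $F(\cN)$, with lifts $x_1$ and $y_1$ that are non-trivial in $\pi_1(M)$. There is an embedded arc $\delta$ from $x$ to $y$, with interior disjoint from $\cN$ and from the singular set, that has a lift $\delta_1$ from $x_1$ to $y_1$ for which $\pi_1(x_1\cup\delta_1\cup y_1)\to\pi_1(M)$ is injective.
\end{lem}

\begin{proof}
Join $x_1$ to $y_1$ by a path in the complement of $p^{-1}(\cN)$, and let $\xi,\eta\in\Gamma$ be the resulting classes of the two curves. By changing the path we can replace $\eta$ with $g\eta g^{-1}$ for any $g\in\Gamma$. Choose open disks $\Delta,\Delta'\subset\partial\Hy^3$ that are moved off themselves by all non-zero powers of $\xi$ and $\eta$, respectively. Let $g\in\Gamma$ be a high power of a loxodromic with attracting point in $\Delta$ and repelling point in $\Delta'$, so that $g$ maps the complement of $\Delta'$ into $\Delta$. Then all non-zero powers of $g\eta g^{-1}$ map the complement of $\Delta$ into $\Delta$. By the ping-pong lemma, $\xi$ and $g\eta g^{-1}$ generate a free group of rank two. After a small perturbation, the corresponding path projects to an arc as required.
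\end{proof}

\begin{lem}\label{lem:power}
Some tubed collar $\cN$ has a split curve on $F(\cN)$ with a capped lift.
\end{lem}

\begin{proof}
Take $\gamma$ from Lemma \ref{lem:curve}, and let $d$ be a common multiple of the degrees of its lifts. Let $R$ be an annulus around $\gamma$ in $F(\cN_0)$, and let $R\times[0,1]$ be a non-singular collar of $R$ on the side away from $\cN_0$. Choose parallel, coherently oriented copies $\gamma^1,\dots,\gamma^d$ of $\gamma$ in $R$. For each $j<d$, attach a $1$-handle inside $R\times[0,1]$ with one foot on $\gamma^j$ and the other on $\gamma^{j+1}$. Delete the arcs of the curves under the feet. Reconnect the loose ends by two disjoint arcs along each handle, twisting by a half turn if necessary to respect orientations.

This gives a tubed collar $\cN$ and a curve $x$ on $F(\cN)$ that winds $d$ times around the solid torus $R\times[0,1]$. Thus $x$ is split. Consider the lift of $x$ next to $\gamma_0$. It is homotopic in $H(\cN)$ into a graph made of $d$ parallel copies of $\gamma_0$, joined in a chain by $d-1$ arcs. Each copy is null-homotopic in $H(\cN)$, so this lift is capped.
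\end{proof}

\begin{lem}\label{lem:commutator}
Some tubed collar $\cN$ has a split curve on $F(\cN)$ whose twelve lifts are all capped.
\end{lem}

\begin{proof}
Let $x$ be a split curve on some $F(\cN)$ with exactly $k$ capped lifts, where $1\le k\le11$. By Lemma \ref{lem:power}, it suffices to find a split curve with more than $k$.

Let $y$ be a parallel copy of $x$. Choose a lift $x_1$ that is not capped and a lift $y_1$ that is. Take $\delta$ from Lemma \ref{lem:arc}, and form $\cN'$ by attaching a thin $1$-handle along $\delta$. Replace $x$ by two nearby parallel copies passing through the foot of the handle, and delete their intersections with the foot. We can label the four loose ends $0,1,2,3$ in cyclic order so that the two remaining arcs, oriented like $x$, run from $0$ to $3$ and from $1$ to $2$.

Do the same at $y$, and join the two sets of loose ends by four disjoint arcs along the handle. The joining arcs may be twisted by any number of quarter turns. So, carrying the labels across the handle and reversing $y$ if necessary, we may assume that the arcs parallel to $y$ run from $1$ to $0$ and from $2$ to $3$. All of these arcs form a single curve $x'$ on $F(\cN')$, which visits the labels in the order $0,3,2,1$. It is homotopic in $\cN'$ to the loop
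\[
x\,y^{-1}x^{-1}y
\]
in the graph $x\cup\delta\cup y$, by a homotopy supported near this graph.

Since $x$ and $y$ are split, the graph has twelve disjoint homeomorphic lifts, and so does $x'$. The lift of $x'$ along $x_1\cup\delta_1\cup y_1$ is non-trivial in $\pi_1(M)$ by the choice of $\delta$. Hence $x'$ is split. A commutator is trivial as soon as one of its entries is, so a lift of $x'$ is capped whenever the corresponding lift of $x$ or of $y$ is capped. This applies to the $k$ lifts of the graph that contain a capped lift of $x$, and also to $x_1\cup\delta_1\cup y_1$.
\end{proof}

\begin{prop}\label{prop:handlebody}
There is a genus two handlebody $U\subset\inter\cO$, missing the singular set, and an abstract handlebody $U^*$ with $\partial U^*=\partial U$, such that:
\begin{enumerate}
\item $p^{-1}(U)$ has twelve components $U_1,\dots,U_{12}$, each $\pi_1$-injective in $M$;
\item the $U_i$ lie in the interiors of disjoint balls $\mathbb B_i\subset\Sp^3$;
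\item each map $p\colon\partial U_i\to\partial U$ extends to a homeomorphism from $\mathbb B_i\setminus\inter U_i$ onto the complement of an open ball in $U^*$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\cN$ and $x$ from Lemma \ref{lem:commutator}, a parallel copy $y$ of $x$, and an arc $\delta$ from Lemma \ref{lem:arc}. Let $U$ be a regular neighborhood of $x\cup\delta\cup y$ in the closure of $\cO\setminus\cN$. It meets $\cN$ in annuli around $x$ and $y$, and it has twelve lifts. One of them is $\pi_1$-injective in $M$, so $\pi_1(U)\to G$ is injective, and (i) follows.

The $24$ lifts of $x$ and $y$ are disjoint curves on $\partial H(\cN)$ that are null-homotopic in $H(\cN)$. By Dehn's lemma and an innermost circle argument, they bound disjoint disks in $H(\cN)$. The interiors of these disks miss every $U_i$. Let $\mathbb B_i$ be a regular neighborhood of the union of $U_i$ and its two disks. This is a regular neighborhood of two disks joined by an arc, so it is a ball. Moreover, $\mathbb B_i\setminus\inter U_i$ is a collar of $\partial U_i$ with $2$-handles attached along the lifts of $x$ and $y$. Thus (iii) holds for the handlebody $U^*$ in which $x$ and $y$ bound disks.
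\end{proof}

\section{Hyperbolic covers of rigid cusped orbifolds}\label{sec:template}

Here, we prove Theorem \ref{thm:template}. Put
\[
\cW=\cO\setminus\inter U,\qquad W=p^{-1}(\cW),\qquad \Sigma_i=\partial U_i .
\]
By Proposition \ref{prop:handlebody}, $W\cup V$ is the connected sum of twelve copies of $U^*$.

Call a compact $3$-manifold \textit{simple} if it is irreducible, its boundary is incompressible, and every incompressible torus in it is boundary parallel. By hyperbolization, a manifold with non-empty boundary is excellent exactly when it is simple, is not a ball, and has only boundary parallel incompressible annuli. We have no control over how $U$ is knotted, so $W$ may fail to be simple. The next two lemmas show that any failure can be repaired.

\begin{lem}\label{lem:holes}
There is a possibly empty compact suborbifold $\cY\subset\inter\cW$ whose preimage is a disjoint union of exteriors $Y_1,\dots,Y_n$ of non-trivial knots, each contained in a ball in $M$, such that $W_0=W\setminus\bigcup_j\inter Y_j$ is simple.
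\end{lem}

\begin{proof}
By Proposition \ref{prop:handlebody}(i), no $U_i$ lies in a ball, a solid torus, or a collar of $\partial M$. In particular $W$ is irreducible. Similarly $\cW$ is irreducible, since $\cO$ is irreducible and $U$ lies in no discal suborbifold.

Suppose that $D\subset W$ is a properly embedded disk with $\partial D\subset\Sigma_i$. Then $\partial D$ is trivial in $\pi_1(U_i)$, so it bounds a disk $D'\subset U_i$. The sphere $D\cup D'$ bounds a ball in $M$, which contains one of the two parts into which $D'$ cuts $U_i$. That part is simply connected, hence a ball, and so $\partial D$ is inessential in $\Sigma_i$. Thus $\partial W$ is incompressible.

Now let $T\subset\inter W$ be an incompressible torus. If $T$ is incompressible in $M$, then it cuts off a collar of $\partial M$, and this collar lies in $W$. Otherwise $T$ bounds a solid torus in $M$ or lies in a ball in $M$. A solid torus would lie in $W$ and compress $T$. So $T$ bounds a compact manifold inside a ball. This manifold lies in $W$ and has incompressible boundary, so it is the exterior of a non-trivial knot. In all cases $T$ separates $W$, with all of the $\Sigma_i$ on one side.

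By the orbifold theorem \cite{BLP}, \cite{BMP}, we can cut $\cW$ along disjoint $\pi_1$-injective Euclidean $2$-suborbifolds into geometric pieces. The preimages of these suborbifolds are incompressible tori that cut $W$ into simple or Seifert fibered pieces. By the previous paragraph, one piece $W_1$ contains all of the $\Sigma_i$. It is therefore the full preimage of the piece of $\cW$ containing $\partial U$. It has boundary of genus two, so it is simple. The components of $W\setminus W_1$ are knot exteriors and at most one collar of $\partial M$. The collar, if present, is the only one meeting $\partial M$, so it too is a full preimage. Adding it to $W_1$ gives $W_0$.
\end{proof}

Let $m_j$ and $l_j$ be the meridian and the longitude of the knot exterior $Y_j$.

\begin{lem}\label{lem:refill}
For $k\in\Z$, let $W(k)$ be obtained from $W_0$ by Dehn filling each $\partial Y_j$ along $l_j+km_j$. Then $W(k)\cup V$ is homeomorphic to $W\cup V$ relative to the boundary. Moreover, $p|_{W_0}$ extends to a twelvefold cover from $W(k)$ to an orbifold with boundary $\partial\cW$.
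\end{lem}

\begin{proof}
We first find disjoint compressing disks $D_j$ for the tori $\partial Y_j$ in $W_0\cup V$. Suppose that they have been found for all $j$ in a proper subset $I$ of the indices. For $j\in I$, a regular neighborhood $Y_j^+$ of $Y_j\cup D_j$ is a submanifold of $\Sp^3$ bounded by a sphere, so it is a ball. The group $\pi_1(W\cup V)$ is free, and each $\partial Y_j$ is incompressible in $Y_j$. Hence one of the remaining tori compresses in $W_0\cup V\cup\bigcup_{j\in I}Y_j$. A compressing disk can be isotoped off the balls $Y_j^+$, which completes the induction.

As $Y_j^+$ is a ball, $\partial D_j=m_j$ by Gordon--Luecke \cite{GL}. The slope $l_j+km_j$ meets $m_j$ once. So replacing $Y_j$ with the filling torus replaces the ball $Y_j^+$ with another ball. This proves the first claim.

Let $\widetilde Y$ be a component of the preimage in $\Hy^3$ of a component of $\cY$, and let $\Phi<G$ be its stabilizer. Every $Y_j$ lies in a ball, and so lifts homeomorphically to $\Hy^3$. Hence $\Phi$ is finite, and each $Y_j$ over $\widetilde Y/\Phi$ can be identified with $\widetilde Y$ compatibly with the projections. The group $\Phi$ preserves the orientation, the longitude slope and, by \cite{GL}, the meridian slope. So it acts on $H_1(\partial\widetilde Y)$ by $\pm1$, and in an invariant flat metric it acts on $\partial\widetilde Y$ by maps $v\mapsto\pm v+v_0$. Such an action extends over a solid torus $S$ with any prescribed meridian. Replacing each of these $Y_j$ by $S$, and $\widetilde Y/\Phi$ by $S/\Phi$, extends the cover.
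\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:template}]
Myers \cite[Theorem 1.1]{Myers} proved that a properly embedded arc in a compact, connected, orientable $3$-manifold without boundary spheres is homotopic, relative to its endpoints, to an arc with excellent exterior. Remove an open solid torus from $B$ and apply this to an arc with both ends on the new boundary torus. We obtain an orientation-preserving embedding $U^*\subset\inter B$ such that $E=B\setminus\inter U^*$ is excellent. Form $Q_0$ by gluing a copy of $E$ to each $\Sigma_i\subset\partial W_0$, using $p\colon\Sigma_i\to\partial U=\partial U^*$.

We claim that $Q_0$ is excellent. The surface $\Sigma=\bigcup_i\Sigma_i$ is incompressible on both sides, so $Q_0$ is irreducible and has incompressible boundary. Let $T$ be an incompressible torus or annulus in $Q_0$, isotoped to meet $\Sigma$ in as few curves as possible. If $T$ meets $\Sigma$, then some copy of $E$ meets $T$ in an incompressible annulus with a boundary curve on $\Sigma$. This annulus is parallel into $\Sigma$, which contradicts minimality. So $T$ lies in one piece. If it lies in a copy of $E$, or is a torus in $W_0$, then it is boundary parallel in $Q_0$. The remaining case is an annulus in $W_0$ with its boundary on tori. A simple manifold with an essential annulus of this kind is Seifert fibered, and $W_0$ is not. This proves the claim.

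Fill the tori $\partial Y_j$ of $Q_0$ as in Lemma \ref{lem:refill}. For large $k$ the result $Q$ is still excellent, by the Dehn filling theorem applied to the double of $Q_0$ along its non-toral boundary. Since $Q$ is the union of $W(k)$ and twelve copies of $E$, it is a twelvefold cover of an orbifold $\cQ$ with boundary $\partial\cO\sqcup\partial B$. Finally, $W(k)\cup V$ is the connected sum of twelve copies of $U^*$. Gluing on $E$ turns each summand into $B$. Thus $Q\cup V$ is the connected sum of twelve copies of $B$, and the core of $V$ is the required knot.
\end{proof}

\section{Geometric limits and volumes}\label{sec:limits}

We now produce knots in $\Sp^3$. Suppose that $A'$ is a compact, possibly disconnected manifold glued to $\partial B$ so that $B\cup A'=\Sp^3$. Gluing twelve copies of $A'$ to $Q$ gives the exterior of a knot $K\subset\Sp^3$, and this exterior covers $\cQ\cup A'$. On the boundary, the cover is $p\colon\partial M\to\partial\cO$.

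\begin{lem}\label{lem:hidden}
If such a knot $K$ is hyperbolic, then it has hidden symmetries, and its cusp shape is that of the figure-eight knot.
\end{lem}

\begin{proof}
Let $\Gamma_0$ be the normal core of $\Gamma_K$ in the orbifold group of $\cQ\cup A'$. The image of $r\in G_\infty$ in this orbifold group acts on $\Gamma_0$ by conjugation. By Mostow--Prasad rigidity, this action is realized by an isometry $\hat r$, which commensurates $\Gamma_K$. It acts with order three on a finite index subgroup of $\pi_1(\partial M)$. So it fixes the corresponding parabolic point and rotates the horospheres there by $\pm2\pi/3$. If $\hat r$ normalized $\Gamma_K$, it would induce a symmetry of $M_K$ that does not preserve the longitude slope, which is impossible. The last claim holds because a linear map of the plane of order three preserves only one conformal structure.
\end{proof}

\begin{defn}
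A \textit{block} is a pair $(A,P)$, where $A\subset\Sp^3$ is a compact $3$-manifold with connected boundary and $P$ is a pants decomposition of $\partial A$, such that $A\setminus P$ has a complete finite-volume hyperbolic metric with totally geodesic boundary.
\end{defn}

\begin{prop}\label{prop:transplant}
Let $(A,P)$ be a block, let $P'\subset\Sp^3\setminus A$ be a possibly empty link, and let $B$ be the exterior of $A\cup P'$. Suppose that $P\cup P'$ has a sequence of surgeries yielding $\Sp^3$ in which every slope tends to infinity. Then there is a hyperbolic link complement $Z$ such that:
\begin{enumerate}
\item $Z$ is obtained by isometrically gluing twelve copies of $A\setminus P$ to a hyperbolic manifold $Q_P$ that depends only on the oriented homeomorphism type of $(B,P)$;
\item a sequence of Dehn fillings of $Z$, converging to $Z$, consists of knot complements with hidden symmetries.
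\end{enumerate}
\end{prop}

\begin{proof}
Choose $Q$ for $B$ as in Theorem \ref{thm:template}, making one choice for each type of $(B,P)$. Let $Q_P$ be $Q$ with its boundary tori and the twelve copies of $P$ removed. Since $Q$ is excellent and these curves are essential and pairwise non-parallel, they define a pared structure together with the tori. So $Q_P$ has a finite-volume hyperbolic metric whose boundary consists of totally geodesic thrice-punctured spheres.

Every homeomorphism between such spheres is isotopic to an isometry. We may therefore glue twelve copies of $A\setminus P$ to $Q_P$ isometrically. Horocycles of equal length are matched, so the resulting metric is complete. The glued manifold $Z$ is the complement of a link in $\Sp^3$, consisting of the core of $V$ and twelve copies of $P\cup P'$.

Push $P$ slightly into $A$, and perform one of the given surgeries on all twelve copies of $P\cup P'$. This amounts to gluing to $Q$ twelve copies of a manifold $A'$ with $B\cup A'=\Sp^3$. Far enough along the sequence the fillings are hyperbolic, and Lemma \ref{lem:hidden} applies.
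\end{proof}

\begin{cor}\label{cor:block}
For every block $(A,P)$, the manifold $A\setminus P$ embeds isometrically in a geometric limit of knot complements with hidden symmetries.
\end{cor}

\begin{proof}
Push $P$ off $A$ to obtain $P'$. The components of $P\cup P'$ cobound disjoint annuli in pairs. Twisting $n$ times along these annuli shows that the surgery with coefficients $1/n$ on $P$ and $-1/n$ on $P'$, in the framings given by the annuli, yields $\Sp^3$.
\end{proof}

\begin{rem}
Cutting a hyperbolic FAL complement along its crossing disks leaves two right-angled ideal polyhedra glued along their white faces \cite[Section 2]{MMT}. This is a block with $A$ a handlebody. So, although long fillings of the crossing circles of a FAL give knots without hidden symmetries \cite{HMW}, every hyperbolic FAL complement reappears, cut open, inside a limit of knots that have them.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:pointed}]
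By tameness, $N$ is homeomorphic to the interior of a compact submanifold of itself. If $N$ is a geometric limit of knot complements, then this submanifold embeds in $\Sp^3$.

Conversely, suppose that $N$ embeds in $\Sp^3$. Purcell and Souto show that $N$ is then a geometric limit of convex cores of one-ended maximal cusps that embed in $\Sp^3$. This is \cite[Lemma 4.2]{PS} when $N$ is convex cocompact, and the reduction to that case is made in Section 3 and in the proof of Proposition 4.1 of \cite{PS}. These convex cores are the manifolds $A\setminus P$ for blocks $(A,P)$. Thus, for any $\epsilon>0$, any compact subset of $N$ has a $(1+\epsilon)$-bilipschitz embedding in some $A\setminus P$. By Corollary \ref{cor:block}, it has a $(1+2\epsilon)$-bilipschitz embedding in a knot complement with hidden symmetries.
\end{proof}

\begin{cor}\label{cor:volumes}
The set $\mathcal V$ of volumes of knot complements with hidden symmetries has order type $\omega^\omega$.
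\end{cor}

\begin{proof}
The volumes of all hyperbolic $3$-manifolds have order type $\omega^\omega$ \cite{Thurston}, so it suffices to find a subset of $\mathcal V$ of type $\omega^k$ for each $k$. Apply Theorem \ref{thm:template} to the exterior of the $k$-component unlink. Let $v(n_1,\dots,n_k)$ be the volume obtained by $1/n_j$ filling on all twelve copies of the $j$th component, where each $n_j$ is large or $\infty$. By Lemma \ref{lem:hidden}, it lies in $\mathcal V$ when all $n_j$ are finite.

We claim that if $v=v(\infty,\dots,\infty,n_{j+1},\dots,n_k)$, with $n_{j+1},\dots,n_k$ finite, then every interval $(v-\epsilon,v]$ contains a subset of $\mathcal V$ of type $\omega^j$. This is clear for $j=0$. For $j>0$, letting $n_j\to\infty$ gives an increasing sequence $v_0<v_1<\cdots$ in the interval. By induction each $(v_{i-1},v_i]$ contains a subset of type $\omega^{j-1}$, and the claim follows.
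\end{proof}

\section{Benjamini--Schramm limits}\label{sec:BS}

In this section we prove Theorem \ref{thm:BS}. We find a suitable crossing circle for an arbitrary knot in Section \ref{subsec:circle}, compare the local geometry before and after drilling it in Section \ref{subsec:stability}, and finish in Section \ref{subsec:proof}. Note that long Dehn fillings of a manifold, including orbifold fillings, converge to it in the metric $\dbs$, because they converge geometrically and their volumes converge.

\subsection{Drilling a crossing circle}\label{subsec:circle}

Let $\|Y\|$ denote the simplicial volume, normalized to equal the volume when $Y$ is hyperbolic. By Perelman's work, a closed orientable Riemannian $3$-manifold $Y$ with scalar curvature $\scal\ge-6$ has volume at least $\|Y\|$; see \cite[Theorem 2.1]{AST}. We need the well-known integral form of this inequality: for every metric on $Y$,
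\begin{equation}\label{eq:perelman}
\|Y\|\le\int_Y|\scal/6|^{3/2}.
\end{equation}
To deduce it, assume $\|Y\|>0$ and take a Yamabe minimizer in the conformal class. Its constant scalar curvature is negative, since otherwise we could rescale its volume to be arbitrarily small. Normalize the curvature to be $-6$, and let $v\ge\|Y\|$ be the volume. By H\"older's inequality,
\[
-6v^{2/3}=\inf_{u}\frac{\int(8|\nabla u|^2+\scal\,u^2)}{\|u\|_6^2}\ge-\|\scal\|_{3/2},
\]
which gives \eqref{eq:perelman}.

\begin{prop}\label{prop:circle}
There is a constant $C_1$ with the following property. For every hyperbolic knot $J$, there is a disk in $\Sp^3$ meeting $J$ transversely in two points, with boundary $c$, such that $X=M_J\setminus c$ is hyperbolic and
\[
\vol(M_J)<\vol(X)\le\vol(M_J)+C_1 .
\]
The twice-punctured disk is incompressible in $X$.
\end{prop}

\begin{proof}
\underline{Step 1}: Choice of $c$. Let $\tau$ be the geodesic that runs from the cusp to itself through a point of self-tangency of the maximal cusp of $M_J$. It is embedded, because its two halves are distinct vertical rays in the cusp. Normalize so that $\{t>1\}$ covers the maximal cusp, and measure horizontal distances in the flat torus $T_1$ at height $1$. The two halves of $\tau$ lie over points $q_1,q_2\in T_1$. Their lifts to $\C$ are centers of horoballs of diameter $1$, so they are at least $1$ apart. In particular, $T_1$ has area at least $\pi/2$. The meridian has length at least $1$, and at most $6$ by \cite{Agol}, \cite{Lackenby}. So the width of $T_1$ perpendicular to the meridian exceeds $1/4$.

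We can therefore choose straight meridians $\mu_1$ and $\mu_2$ that are at least $1/10$ apart, with $\mu_i$ passing within $1/10$ of $q_i$. Place them at height $2$. Let $\tau'$ be the part of $\tau$ below height $2$, with its ends tilted so that they lie on $\mu_1$ and $\mu_2$. Let $D$ be the union of a narrow band along $\tau'$ and the two vertical annuli above $\mu_1$ and $\mu_2$. This is a twice-punctured disk. Put $c=\partial D$. Then $M_J\setminus D$ is homeomorphic to $M_J\setminus\tau$, compatibly with the maps to $\pi_1(M_J)$.

The curve $c$ represents $\alpha\beta$ or $\alpha\beta^{-1}$, where $\alpha$ and $\beta$ are parabolics with distinct fixed points. A half-twist in the band exchanges the two options. Their traces are $2\pm z$ for some $z\neq0$, so we may choose the band, with at most one full twist, so that $c$ is loxodromic. All three boundary curves of $D$ are then non-trivial in $\pi_1(M_J)$. Hence $X$ is irreducible and $D$ is incompressible.

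\underline{Step 2}: Hyperbolicity. Let $T\subset X$ be an incompressible torus meeting $D$ minimally. Each curve of $T\cap D$ is essential in both surfaces, so it is parallel in $D$ to $c$ or to a meridian of $J$. There are three cases.

If $T$ is incompressible in $M_J$, then it bounds a cusp neighborhood. This neighborhood cannot contain the loxodromic curve $c$, so $T$ is peripheral in $X$.

If $T$ lies in a ball in $M_J$, then $T\cap D$ is empty, and $\pi_1(T)$ injects into the kernel of $\pi_1(M_J\setminus\tau)\to\pi_1(M_J)$. This kernel is the fundamental group of the complement in $\Hy^3$ of a locally finite family of disjoint geodesics. It is free, since the distance from a generic point has just one critical point on each geodesic. So this case does not occur.

Otherwise $T$ bounds a solid torus $S\subset M_J$, which must contain $c$. The image of $\pi_1(S)$ contains no parabolics, so all curves of $T\cap D$ are parallel to $c$. There is at least one, as $T$ separates $c$ from $J$. The innermost one bounds a disk in $\Sp^3\setminus\inter S$, so they are all longitudes of $S$. The outermost one cobounds an annulus in $S$ with $c$. Hence $c$ is a core of $S$, and $T$ is peripheral.

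Finally, $X$ is not Seifert fibered, because it has a hyperbolic filling. So $X$ is hyperbolic, and $\vol(X)>\vol(M_J)$.

\underline{Step 3}: The upper bound. The graph $\mu_1\cup\tau'\cup\mu_2$ consists of boundedly many arcs of bounded length and curvature. In the universal cover these arcs meet at angles bounded below, and otherwise stay a definite distance apart. Inside the horoballs this follows from Step 1. Near a point where two horoballs are tangent, it holds because every other horoball is at distance at least $\log2$. All of these bounds are independent of $J$. So we may take $c$ to have universally bounded length and derivatives up to order four, and an embedded tubular neighborhood of a universal radius $\varrho>0$.

Remove the tube of radius $\varrho/2$. In Fermi coordinates, change the metric on the rest of the larger tube so that it is a product near the new boundary. This can be done with universal bounds on the volume and curvature of the changed region. Also truncate the cusp of $J$ far out, changing the warping function on an interval of length one so that it becomes constant. Here the curvature is bounded and the volume is as small as we like. Doubling gives a smooth metric on a closed manifold $Y$ with $\|Y\|=2\vol(X)$ and
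\[
\int_Y|\scal/6|^{3/2}\le2\vol(M_J)+2C_1
\]
for a universal $C_1$. Now apply \eqref{eq:perelman}.
\end{proof}

\subsection{Stability of local geometry}\label{subsec:stability}

The next lemma uses the case of near equality in the Jacobian estimate of Besson--Courtois--Gallot. Near equality was studied in \cite{BCG}, and for representations of a fixed group by Francaviglia--Savini \cite{FS}. Here both groups vary, so we give the argument.

\begin{lem}\label{lem:stability}
Let $X_n$ be closed, orientable hyperbolic $3$-orbifolds, and suppose that the underlying space of $X_n$ is homeomorphic to a hyperbolic manifold $N_n$, oriented accordingly. If $\vol(X_n)/\vol(N_n)\to1$, then $\dbs(X_n,N_n)\to0$.
\end{lem}

\begin{proof}
We first recall the natural map, omitting the index $n$. Write $X=\Hy^3/\Lambda$ and $N=\Hy^3/\Lambda'$, and let $\rho\colon\Lambda\to\Lambda'$ be the surjection induced by the homeomorphism. There is a measurable $\rho$-equivariant map $\phi\colon\partial\Hy^3\to\partial\Hy^3$; see \cite{Francaviglia}. Let $\nu_x$ be the visual probability measure at $x$. The measures $\phi_*\nu_x$ have no atoms. Otherwise, ergodicity of $\Lambda$ on pairs of points would make $\phi$ constant, and $\Lambda'$ would have a fixed point.

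Let $\beta_y(\theta)$ be the unit vector at $y$ pointing toward $\theta\in\partial\Hy^3$. The natural map sends $x$ to the barycenter $\Psi(x)$ of $\phi_*\nu_x$, which is defined by $\int\beta_{\Psi(x)}(\phi\theta)\,d\nu_x=0$. It is smooth and $\rho$-equivariant, so it induces a map $X\to N$ of degree one. Differentiating the defining equation gives $(I-\mathsf H)\,d\Psi=2\mathsf L$, where
\begin{align*}
\mathsf Hu&=\int\langle u,\beta_{\Psi(x)}(\phi\theta)\rangle\,\beta_{\Psi(x)}(\phi\theta)\,d\nu_x,\\
\mathsf Lv&=\int\langle v,\beta_x(\theta)\rangle\,\beta_{\Psi(x)}(\phi\theta)\,d\nu_x .
\end{align*}
By the Cauchy--Schwarz inequality, $\langle\mathsf Lv,u\rangle^2\le\frac13|v|^2\langle\mathsf Hu,u\rangle$. Since $\mathsf H$ is non-negative with trace one,
\begin{equation}\label{eq:jac}
|\Jac\Psi|\le\frac{8}{\sqrt{27}}\cdot\frac{\sqrt{\det\mathsf H}}{\det(I-\mathsf H)}\le1,
\end{equation}
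and the middle term tends to $1$ only if $\mathsf H\to I/3$ \cite[Appendix B]{BCG}.

We have $\int_X\Jac\Psi=\vol(N)$. Let $\Xi\subset X$ be the set of points that share their image with another point. Since $\Psi$ is onto, the area formula and \eqref{eq:jac} give
\[
\int_\Xi|\Jac\Psi|\le2\bigl(\vol(X)-\vol(N)\bigr).
\]
Restoring the index, we can thus find $\delta_n\to0$ such that the set $E_n$ of non-singular points outside $\Xi_n$ with $\Jac\Psi_n\ge1-\delta_n$ satisfies $\vol(E_n)/\vol(X_n)\to1$. Map each frame over $E_n$ to a frame in $N_n$ by the orthogonal factor in the polar decomposition of $d\Psi_n$. This map is injective and changes volume by a factor between $1-\delta_n$ and $1$. It therefore suffices to prove the following: for any sequence of frames over $E_n$, the groups $\Lambda_n$ and $\Lambda_n'$, viewed from these frames and their images, have the same limit along any subsequence on which both converge.

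Conjugate so that all of these frames are a fixed frame at $o\in\Hy^3$. Then $\Psi_n(o)=o$, and $d\Psi_n$ is symmetric and positive at $o$. By \eqref{eq:jac}, $\mathsf H_n\to I/3$. It follows that $\limsup\|3\mathsf L_n\|\le1$ and $\det(3\mathsf L_n)\to1$. So $3\mathsf L_n$ accumulates only on rotations. As $d\Psi_n-3\mathsf L_n\to0$, we get $3\mathsf L_n\to I$. Taking traces,
\[
\int\langle\beta_o(\theta),\beta_o(\phi_n\theta)\rangle\,d\nu_o\to1,
\]
so $\phi_n$ converges to the identity in measure. The barycenter is weakly continuous on measures without atoms. Hence $\Psi_n$ converges to the identity uniformly on compact subsets of $\Hy^3$.

If $g_n\in\Lambda_n$ converges to $g$, then $\rho_n(g_n)\Psi_n=\Psi_ng_n$ shows that $\rho_n(g_n)\to g$. Conversely, let $g_n'\in\Lambda_n'$ converge to $g'$. For large $n$ we have $g_n'o=\Psi_n(z_n)$ for a bounded sequence $z_n$. The image of $o$ in $X_n$ is not in $\Xi_n$, so $z_n=g_no$ for a bounded sequence $g_n\in\Lambda_n$. Then $\rho_n(g_n)o=g_n'o$, and so $\rho_n(g_n)=g_n'$ because $\Lambda_n'$ acts freely. By the first part, every limit point of $g_n$ equals $g'$. The two limit groups therefore coincide.
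\end{proof}

\subsection{Twelvefold copies of a knot}\label{subsec:proof}

\begin{proof}[Proof of Theorem \ref{thm:BS}]
Given $J$, take $c$, $D$ and $X=X_J$ from Proposition \ref{prop:circle}. By Adams \cite{Adams}, $D$ is isotopic in $X$ to a totally geodesic thrice-punctured sphere. Cutting along it gives $A\setminus P$ for a block $(A,P)$. Here $B=\Sp^3\setminus\inter A$ is a regular neighborhood of $J\cup D$, which is a genus two handlebody, and $P$ consists of a copy of $c$ and two meridians of $J$.

The curves of $P$ bound disjoint disks in $B$. So $P$ is an unlink, and $1/n$ surgery on its components yields $\Sp^3$. Also, these disks cut $B$ into two balls, so there are only two possibilities for the oriented homeomorphism type of $(B,P)$, corresponding to the two connected trivalent graphs with two vertices. Proposition \ref{prop:transplant}, with $P'$ empty, gives a link complement $Z_J$ with
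\[
\vol(Z_J)=12\vol(X_J)+\vol(Q_P),
\]
where $\vol(Q_P)$ is at most a universal constant $C_2$. Let $\mathcal K(J)$ consist of those knots $K$ from Proposition \ref{prop:transplant}(ii) for which
\[
\vol(Z_J)-\vol(M_K)<1\quad\text{and}\quad\dbs(M_K,Z_J)<1/\vol(M_J).
\]
This set is infinite, since the volumes of the fillings approach $\vol(Z_J)$ strictly from below. Part (i) holds with $C=12C_1+C_2+1$.

Now suppose that $\vol(M_{J_n})\to\infty$. For each $R$, the $R$-neighborhood of the geodesic surface $D$ in $X_J$ has volume at most $2\pi\int_{-R}^R\cosh^2t\,dt$. The $R$-ball about any other point of $X_J$ appears isometrically in each of the twelve copies of $A\setminus P$ in $Z_J$. These points account for all but a bounded amount of the volume of both manifolds. Hence $\dbs(Z_{J_n},X_{J_n})\to0$.

It remains to compare $X_{J_n}$ with $M_{J_n}$. Fill the cusp of $J_n$ in both along the same long slope. In $X_{J_n}$, also fill the cusp of $c$ along a large multiple of its meridian. This gives a closed hyperbolic orbifold $X_n$ and a closed hyperbolic manifold $N_n$, and $N_n$ is the underlying space of $X_n$. Choose the fillings so long that they change both the volumes and the Benjamini--Schramm measures by less than $1/n$. By Proposition \ref{prop:circle}, $\vol(X_n)/\vol(N_n)\to1$. Lemma \ref{lem:stability} then gives $\dbs(X_{J_n},M_{J_n})\to0$, and part (ii) follows from the triangle inequality.
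\end{proof}

\begin{rem}
By Lemma \ref{lem:hidden}, every knot with hidden symmetries constructed here has the cusp shape of the figure-eight knot. So Theorems \ref{thm:BS} and \ref{thm:pointed} hold within a class of knots sharing a single cusp shape. This is consistent with the obstructions in \cite{HMW}, \cite{CDM}, \cite{CDHMMW} and \cite{Mondal}, which use the cusp of the knot. In our limits, that cusp is out of sight.
\end{rem}

Theorem \ref{thm:BS} controls the geometry at most points, but not at a prescribed one. Our methods do not settle the pointed version beyond the manifolds of Theorem \ref{thm:pointed} and their limits.

\begin{ques}
If a hyperbolic $3$-manifold without cusps is a geometric limit of knot complements, must it be a geometric limit of knot complements with hidden symmetries?
\end{ques}

\begin{thebibliography}{99}

\bibitem{ABB}
{\scshape Abert, M.; Bergeron, N.; Biringer, I.; Gelander, T.; Nikolov, N.; Raimbault, J.; Samet, I.}
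On the growth of $L^2$-invariants for sequences of lattices in Lie groups.
{\em Ann. of Math. (2)} {\bf 185} (2017), 711--790.

\bibitem{Adams}
{\scshape Adams, C.}
Thrice-punctured spheres in hyperbolic 3-manifolds.
{\em Trans. Amer. Math. Soc.} {\bf 287} (1985), 645--656.

\bibitem{Agol}
{\scshape Agol, I.}
Bounds on exceptional Dehn filling.
{\em Geom. Topol.} {\bf 4} (2000), 431--449.

\bibitem{AST}
{\scshape Agol, I.; Storm, P.; Thurston, W.}
Lower bounds on volumes of hyperbolic Haken 3-manifolds. With an appendix by N. Dunfield.
{\em J. Amer. Math. Soc.} {\bf 20} (2007), 1053--1077.

\bibitem{BCG}
{\scshape Besson, G.; Courtois, G.; Gallot, S.}
Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative.
{\em Geom. Funct. Anal.} {\bf 5} (1995), 731--799.

\bibitem{BBCW}
{\scshape Boileau, M.; Boyer, S.; Cebanu, R.; Walsh, G.}
Knot commensurability and the Berge conjecture.
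{\em Geom. Topol.} {\bf 16} (2012), 625--664.

\bibitem{BLP}
{\scshape Boileau, M.; Leeb, B.; Porti, J.}
Geometrization of 3-dimensional orbifolds.
{\em Ann. of Math. (2)} {\bf 162} (2005), 195--290.

\bibitem{BMP}
{\scshape Boileau, M.; Maillot, S.; Porti, J.}
Three-dimensional orbifolds and their geometric structures.
{\em Panoramas et Synth\`eses} {\bf 15}, Soc. Math. France, 2003.

\bibitem{CDHMMW}
{\scshape Chesebro, E.; DeBlois, J.; Hoffman, N.; Millichap, C.; Mondal, P.; Worden, W.}
Dehn surgery and hyperbolic knot complements without hidden symmetries.
arXiv:2009.14765.

\bibitem{CDM}
{\scshape Chesebro, E.; DeBlois, J.; Mondal, P.}
Generic hyperbolic knot complements without hidden symmetries.
arXiv:1910.04712.

\bibitem{DGH}
{\scshape DeBlois, J.; Gharagozlou, A.; Hoffman, N.}
Knot complements decomposing into prisms.
arXiv:2507.01263.

\bibitem{Francaviglia}
{\scshape Francaviglia, S.}
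Constructing equivariant maps for representations.
{\em Ann. Inst. Fourier} {\bf 59} (2009), 393--428.

\bibitem{FS}
{\scshape Francaviglia, S.; Savini, A.}
Volume rigidity at ideal points of the character variety of hyperbolic 3-manifolds.
{\em Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} {\bf 20} (2020), 1325--1344.

\bibitem{GL}
{\scshape Gordon, C.; Luecke, J.}
Knots are determined by their complements.
{\em J. Amer. Math. Soc.} {\bf 2} (1989), 371--415.

\bibitem{HMW}
{\scshape Hoffman, N.; Millichap, C.; Worden, W.}
Symmetries and hidden symmetries of $(\epsilon,d_L)$-twisted knot complements.
arXiv:1909.10571.

\bibitem{Kawauchi}
{\scshape Kawauchi, A.}
Almost identical imitations of $(3,1)$-dimensional manifold pairs.
{\em Osaka J. Math.} {\bf 26} (1989), 743--758.

\bibitem{Lackenby}
{\scshape Lackenby, M.}
Word hyperbolic Dehn surgery.
{\em Invent. Math.} {\bf 140} (2000), 243--282.

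\bibitem{MR}
{\scshape Maclachlan, C.; Reid, A.W.}
The arithmetic of hyperbolic 3-manifolds.
{\em Graduate Texts in Mathematics} {\bf 219}, Springer, 2003.

\bibitem{MMT}
{\scshape Meyer, J.S.; Millichap, C.; Trapp, R.}
Arithmeticity and hidden symmetries of fully augmented pretzel link complements.
arXiv:1811.00679.

\bibitem{Mondal}
{\scshape Mondal, P.}
Hidden symmetries and Dehn surgery on tetrahedral links.
arXiv:2406.08456.

\bibitem{Morgan}
{\scshape Morgan, J.}
On Thurston's uniformization theorem for three-dimensional manifolds.
{\em The Smith conjecture}, Academic Press, 1984, 37--125.

\bibitem{Myers}
{\scshape Myers, R.}
Excellent 1-manifolds in compact 3-manifolds.
{\em Topology Appl.} {\bf 49} (1993), 115--127.

\bibitem{NR}
{\scshape Neumann, W.; Reid, A.W.}
Arithmetic of hyperbolic manifolds.
{\em Topology '90}, de Gruyter, 1992, 273--310.

\bibitem{PS}
{\scshape Purcell, J.; Souto, J.}
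Geometric limits of knot complements.
{\em J. Topol.} {\bf 3} (2010), 759--785. Numbering as in arXiv:0902.1662.

\bibitem{RW}
{\scshape Reid, A.W.; Walsh, G.}
Commensurability classes of 2-bridge knot complements.
{\em Algebr. Geom. Topol.} {\bf 8} (2008), 1031--1057.

\bibitem{Riley}
{\scshape Riley, R.}
A quadratic parabolic group.
{\em Math. Proc. Cambridge Philos. Soc.} {\bf 77} (1975), 281--288.

\bibitem{Thurston}
{\scshape Thurston, W.}
The geometry and topology of 3-manifolds.
Lecture notes, Princeton University, 1978.

\end{thebibliography}

\end{document}
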